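\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\rn}{\mathbb R^n}
\newcommand{\sn}{S^{n-1}}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K^n}
\newcommand{\Ha}{\mathcal H}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Funk Transform and Isoperimetry]{Funk Transform Estimates and the Isoperimetric Inequality in Normed Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 52A40; Secondary 44A12, 52A21}
\keywords{Funk transform, intersection bodies, Hausdorff measure, isoperimetric inequality.}

\begin{abstract}
In all sufficiently high dimensions, the Hausdorff measures of every normed space are shown to satisfy the isoperimetric inequality with the sharp Euclidean constant. In particular, the area of the unit sphere is minimal exactly for Euclidean norms. This settles a 1956 problem of Busemann and Petty in all but finitely many dimensions. The underlying result is a sharp lower bound for the volume of the polar intersection body. It strengthens the Busemann intersection inequality and comes from a norm estimate for a maximal Funk transform. A restriction on the dimension is necessary: the isoperimetric inequality fails for $2\le n\le 5$, and the Euclidean sphere is not the smallest one for $n=3$.
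\end{abstract}

\maketitle

\section{Introduction}

Let $\K$ be the class of origin-symmetric convex bodies in $\rn$. Each $K\in\K$ is the unit ball of a norm. We write $\Ha^k_K$ for the $k$-dimensional Hausdorff measure of this norm, normalized to agree with the volume $V_k$ in Euclidean $k$-space. If $\Omega$ is a bounded Lipschitz domain with outer unit normal $\nu$, then
\begin{equation}\label{haus}
\Ha^n_K(\Omega)=b_n\frac{V_n(\Omega)}{V_n(K)},\qquad
\Ha^{n-1}_K(\partial\Omega)=b_{n-1}\int_{\partial\Omega}\frac{dS}{V_{n-1}(K\cap\nu^\perp)},
\end{equation}
where $b_k$ is the volume of the Euclidean unit $k$-ball and $dS$ is the Euclidean area element; see Busemann \cite{Bu47} and Kirchheim \cite{Ki}.

The sections in (\ref{haus}) are described by the Funk transform. For a function $f$ on $\sn$, let $(Ff)(u)$ be its mean value over $\sn\cap u^\perp$. The intersection body $IK$ has the radial function
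\begin{equation}\label{ik}
\rho_{IK}(u)=V_{n-1}(K\cap u^\perp)=b_{n-1}(F\rho_K^{n-1})(u).
\end{equation}
Busemann proved that $IK$ is convex for $K\in\K$ \cite{Bu49a}, and that its polar $(IK)^\circ$ solves the isoperimetric problem in the normed space \cite{Bu49b}. His intersection inequality \cite{Bu53} states that
\begin{equation}\label{bus}
V_n(IK)\le b_{n-1}^n\,b_n^{2-n}\,V_n(K)^{n-1}.
\end{equation}
This is the sharp estimate $\|Ff\|_n\le\|f\|_{n/(n-1)}$ written for $f=\rho_K^{n-1}$. Lutwak \cite{Lu} pointed out the link with Radon transforms. Rubin \cite{Ru} developed it into a general way of obtaining inequalities for sections from norm estimates, and his paper is our starting point.

The volume $\Ha^n_K(K)$ always equals $b_n$, but the area of the unit sphere depends on the norm. For $n=2$ it lies between $6$ and $8$, by Go\l\k{a}b's theorem. In their 1956 list of problems, Busemann and Petty \cite{BP} showed that its maximum is $2nb_{n-1}$, attained by parallelotopes, and asked for the minimum. The conjectured answer for $n\ge3$ is the Euclidean value $nb_n$, which for $n=3$ is shared by the rhombic dodecahedron; see \'Alvarez Paiva and Thompson \cite{AT}, and \cite{Th} for background. The classical lower bounds pass through the volume product and are not sharp. To our knowledge, the minimum has not been determined for any $n\ge3$.

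More generally, one may ask whether the Euclidean isoperimetric inequality holds for the measures (\ref{haus}). For Holmes--Thompson measures, this question is equivalent to Petty's projection conjecture, a proof of which for $n\ge4$ is given in the recent preprint \cite{OA}. For Hausdorff measures one needs a sharp lower bound for $V_n((IK)^\circ)$. It does not follow from (\ref{bus}), because the Blaschke--Santal\'o inequality points the wrong way. We obtain it by estimating the maximal operator
\begin{equation}\label{max}
(F^\#f)(\theta)=\max_{u\in\sn}|u\cdot\theta|\,(Ff)(u).
\end{equation}

Several earlier ideas enter the proof. Fish, Nazarov, Ryabogin and Zvavitch \cite{FNRZ} and Alfonseca, Nazarov, Ryabogin and Yaskin \cite{ANRY} studied intersection bodies near the ball. They removed the second spherical harmonic by a linear map and used the decay of the remaining multipliers. Positions of the type we use were considered by Bastero and Romance \cite{BR}. Controlling marginals by moments of the inner product of two independent vectors is a standard device in the study of randomized sums \cite{BCG}. Our estimates apply to all bodies in $\K$, with no smoothness or closeness to a ball.

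\medskip
\noindent{\bf Plan of the Paper.} In Section 2 we choose a position of the body and bound the Laplacian of its section function by an entropy. Section 3 converts this bound into a norm estimate for $F^\#$. Section 4 contains the geometric inequalities and the counterexamples in low dimensions.

\medskip
\noindent{\bf Main Results.} Theorems \ref{polar} and \ref{isop} provide an absolute constant $n_0$ such that, for all $n\ge n_0$, all $K\in\K$ and all bounded Lipschitz domains $\Omega$,
\begin{align}
V_n((IK)^\circ)\,V_n(K)^{n-1}&\ge (b_n/b_{n-1})^n,\label{A}\\
\Ha^{n-1}_K(\partial\Omega)&\ge n\,b_n^{1/n}\,\Ha^n_K(\Omega)^{(n-1)/n},\label{B}\\
\Ha^{n-1}_K(\partial K)&\ge n\,b_n.\label{C}
\end{align}
All three inequalities are sharp, and equality in any of them forces $K$ to be an ellipsoid. By Proposition \ref{low}, (\ref{A}) and (\ref{B}) are false for $2\le n\le5$, and (\ref{C}) is false for $n=3$. The constant $n_0$ is effective, but we have not computed it. The remaining dimensions below $n_0$ are left open.

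\medskip
\noindent{\bf Notation.} Integrals without an indicated domain, and the norms $\|\cdot\|_p$, refer to the invariant probability measure $d_*\theta$ on $\sn$. The symbols $\nabla$ and $\Delta$ denote the spherical gradient and Laplacian. On spherical harmonics of degree $k$, the operators $-\Delta$ and $F$ have eigenvalues $\Lambda_k=k(k+n-2)$ and $\lambda_k$, respectively. We write $\E$ for expectation and $I$ for the identity matrix. The letters $c,C$ denote positive absolute constants which may change from line to line. Constants such as $C_p$ depend only on the indicated parameter.

\section{Sobolev Norm Estimates for Funk Transforms and Central Sections of Convex Bodies}

\subsection{Preliminaries}
Every $K\in\K$ has a linear image whose uniform random vector $X$ is isotropic, that is, $\E XX^T=I$. We need three classical properties of such a vector; see \cite[Chapters 2 and 3]{BGVV}.

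\smallskip
(a) For every seminorm $N$ and every $p\ge1$, $(\E N(X)^p)^{1/p}\le C_p\,\E N(X)$ (Borell).

(b) The orthogonal projection of $X$ onto an $r$-dimensional subspace has a density bounded by $C_r$.

(c) For $u\in\sn$, the density of $X\cdot u$ at zero lies between $c$ and $C$ (Hensley \cite{He}).

\smallskip
We also use two facts about the sphere.

\smallskip
(d) If $Q$ has mean zero and geodesic Lipschitz constant $a$, then $\int e^{sQ}\le e^{Cs^2a^2/n}$ for all real $s$ \cite{Le}.

(e) If $Z$ is a spherical harmonic of degree $k$ and $p\ge2$, then $\|Z\|_p\le(p-1)^{k/2}\|Z\|_2$ \cite{Be}.

\smallskip
For an integer $2\le r\le n$, let $\mathcal P_r$ be the compact convex set of symmetric matrices $A$ with $0\le A\le I$ and $\tr A=r$.

\begin{lemma}\label{neg}
If $X$ is as above and $A\in\mathcal P_r$, then $\E(AX\cdot X)^{-(r-1)/2}\le C_r$.
\end{lemma}

\begin{proof}
Diagonalization shows that $A$ is a convex combination of orthogonal projections of rank $r$. Since $t\mapsto t^{-(r-1)/2}$ is convex, it suffices to treat one such projection. By (b), the expectation is then at most
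\[
1+C_r\int_{\{y\in\mathbb R^r:\ |y|\le1\}}|y|^{1-r}\,dy,
\]
which is finite and depends only on $r$.
\end{proof}

\subsection{Choice of the Position}

\begin{lemma}\label{pos}
There is an absolute constant $n_1$ with the following property. For $n\ge n_1$, every $K\in\K$ has an invertible linear image $L$ such that $f=\rho_L^{n-1}$ satisfies, for all $u\in\sn$,
\begin{gather}
\int f=1,\qquad \int(\theta\cdot u)^2f(\theta)\,d_*\theta=\frac1n,\label{p1}\\
c\le(Ff)(u)\le C,\label{p2}\\
\int\frac{(\theta\cdot u)^{2j}}{(1-(\theta\cdot u)^2)^{10}}\,(1+f(\theta))\,d_*\theta\le Cn^{-j},\qquad j=1,\dots,8.\label{p3}
\end{gather}
\end{lemma}

\begin{proof}
We may assume that the uniform vector $X$ of $K$ is isotropic. For $A\in\mathcal P_7$, set
\[
G(A)=\E\big[XX^T(AX\cdot X)^{-3/2}\big].
\]
By Lemma \ref{neg}, the variables $(AX\cdot X)^{-3/2}$ are uniformly bounded in $L^2$. Since $X$ is bounded, uniform integrability shows that $G$ is continuous. The Cauchy--Schwarz inequality gives
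\[
\frac{(\E|X\cdot u|)^2}{\E(AX\cdot X)^{3/2}}\le G(A)u\cdot u\le\big(\E(X\cdot u)^4\big)^{1/2}\big(\E(AX\cdot X)^{-3}\big)^{1/2}.
\]
As $\E(AX\cdot X)=7$, property (a) and Lemma \ref{neg} yield $cI\le G(A)\le CI$. Hence the matrix
\[
\Psi(A)=\frac{7\,G(A)^{-1}}{\tr \big(G(A)^{-1}\big)}
\]
has trace $7$ and satisfies $cI\le n\Psi(A)\le CI$. For large $n$, $\Psi$ therefore maps $\mathcal P_7$ into itself. By Brouwer's theorem it has a fixed point $A$.

Put $T=(nA)^{1/2}$ and $Y=TX$. Then $cI\le T\le CI$, and
\begin{equation}\label{scalar}
\E\big[YY^T|Y|^{-3}\big]=n^{-1/2}A^{1/2}G(A)A^{1/2}
\end{equation}
is a multiple of $I$. Let $L$ be the dilate of $TK$ for which $\int f=1$. Integration in polar coordinates shows that
\begin{equation}\label{law}
\int\varphi f=\frac{\E\big[\varphi(Y/|Y|)\,|Y|^{-1}\big]}{\E|Y|^{-1}}
\end{equation}
for every measurable $\varphi\ge0$. Together with (\ref{scalar}), this proves (\ref{p1}). By (\ref{ik}), $(Ff)(u)$ is proportional to the density of $Y\cdot u$ at zero. This density lies between two absolute constants, by (c) and the bounds for $T$. Since $\int Ff=1$, we get (\ref{p2}).

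Let $\Pi$ and $\Pi'$ be the orthogonal projections onto $u^\perp$ and $(T^{-1}u)^\perp$. Then
\[
|\Pi Y|=\min_{s\in\mathbb R}|TX-su|\ge c\,|\Pi'X|.
\]
For $n\ge62$, Lemma \ref{neg} applies to $61\,\Pi'/(n-1)\in\mathcal P_{61}$ and gives $\E|\Pi Y|^{-60}\le Cn^{-30}$. Take for $\varphi$ the fraction in (\ref{p3}). By H\"older's inequality with exponents $3,3,3$ and by (a), the numerator in (\ref{law}) is
\[
\E\big[(Y\cdot u)^{2j}\,|Y|^{19-2j}\,|\Pi Y|^{-20}\big]\le Cn^{(19-2j)/2}\,n^{-10}=Cn^{-j-1/2}.
\]
The denominator is at least $(\E|Y|^2)^{-1/2}\ge cn^{-1/2}$. Thus $\int\varphi f\le Cn^{-j}$. The same computation for a Euclidean ball, with $T=I$, gives $\int\varphi\le Cn^{-j}$. This proves (\ref{p3}).
\end{proof}

\subsection{Entropy Estimates}\label{ent}
Let $f$ be the function from Lemma \ref{pos}. We set
\[
q=Ff,\qquad \delta=\frac1n\int f\log f,\qquad H=\|\sqrt f-1\|_2.
\]
We have $H^2=2-2\int\sqrt f$ and $f\log f\ge2(f-\sqrt f)$. Hence
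\begin{equation}\label{hell}
H^2\le\min(2,\,n\delta).
\end{equation}
The function $f$ is even, and by (\ref{p1}) it has no harmonic of degree two. Therefore
\[
q=1+P+R,
\]
where $P$ is the sum of the harmonics of $q$ of degrees $4$ and $6$, and $R$ contains the degrees $k\ge8$.

\begin{proposition}\label{sob}
The distribution $\Delta q$ belongs to $L^2(\sn)$, and
\begin{equation}\label{sobest}
\|\Delta q\|_2^2\le C\min\big(\sqrt\delta,\ \sqrt n\,\delta\big),\qquad \|\Delta R\|_2^2\le C\delta/n.
\end{equation}
\end{proposition}

\begin{proof}
We begin with the well-known formula
\begin{equation}\label{sq}
(F^2\varphi)(u)=\kappa_n\int\frac{\varphi(\theta)\,d_*\theta}{\sqrt{1-(u\cdot\theta)^2}},\qquad 0<\kappa_n\le1.
\end{equation}
To verify it, choose a random unit vector $v\perp u$, and then a random unit vector $\theta\perp v$. The law of $\theta$ is invariant under rotations fixing $u$. The variable $t=u\cdot\theta$ has density proportional to $(1-t^2)^{(n-4)/2}$, whereas under $d_*\theta$ the exponent is $(n-3)/2$. The bound $\kappa_n\le1$ follows by taking $\varphi=1$.

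By the Funk--Hecke theorem, the operator with kernel $(u\cdot\theta)^{2j}$ acts on harmonics of degree $k$ as multiplication by a number $a_{j,k}$. This kernel is a positive semidefinite polynomial kernel of degree $2j$. Hence $a_{j,k}\ge0$, and $a_{j,k}=0$ for $k>2j$. The Taylor coefficients of $(1-t^2)^{-1/2}$ lie in $[0,1]$, so (\ref{sq}) implies
\[
\lambda_k^2\le\sum_{j\ge k/2}a_{j,k}.
\]
Let $g=f-1=\sum_kg_k$ be the expansion in spherical harmonics, and put
\[
J_j=\iint(u\cdot\theta)^{2j}g(u)g(\theta)\,d_*u\,d_*\theta=\sum_ka_{j,k}\|g_k\|_2^2.
\]
For $k\le2j$ we have $\Lambda_k\le4nj^2$. Rearranging nonnegative terms, we obtain
\begin{equation}\label{series}
\sum_{k\ge2\ell}\Lambda_k^2\lambda_k^2\|g_k\|_2^2\le16n^2\sum_{j\ge\ell}j^4J_j.
\end{equation}
The left-hand side is $\|\Delta q\|_2^2$ for $\ell=2$, and $\|\Delta R\|_2^2$ for $\ell=4$.

First let $\ell\in\{3,4\}$. We use the inequalities
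\[
\sum_{j\ge\ell}j^4t^{2j}\le\frac{Ct^{2\ell}}{(1-t^2)^5},\qquad |g|\le|\sqrt f-1|\,\sqrt{2(1+f)}.
\]
With $t=u\cdot\theta$, the Cauchy--Schwarz inequality on $\sn\times\sn$ and (\ref{p3}) give
\begin{equation}\label{tail}
\begin{split}
\sum_{j\ge\ell}j^4J_j&\le CH^2\left(\iint\frac{t^{4\ell}\,(1+f(u))(1+f(\theta))}{(1-t^2)^{10}}\,d_*u\,d_*\theta\right)^{1/2}\\
&\le CH^2n^{-\ell}.
\end{split}
\end{equation}

The term $J_2$ requires an additional gain. Set $Q(u)=\int(u\cdot\theta)^4g(\theta)\,d_*\theta$. Then $\int Q=0$ and $J_2=\int Qf$. By Cauchy--Schwarz and (\ref{p3}) with $j=4$, we have $|Q|\le CHn^{-2}$. On each great circle, $Q$ is a trigonometric polynomial of degree at most four. Bernstein's inequality shows that its Lipschitz constant $a$ is at most $CHn^{-2}$. For $s>0$, Jensen's inequality for the measure $f\,d_*\theta$ and property (d) yield
\[
s\int Qf\le\int f\log f+\log\int e^{sQ}\le n\delta+Cs^2a^2/n.
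\]
Dividing by $s$ and optimizing, we find
\begin{equation}\label{four}
J_2\le Ca\sqrt\delta\le CHn^{-2}\sqrt\delta.
\end{equation}

Now (\ref{series})--(\ref{four}) give
\[
\|\Delta q\|_2^2\le C\big(H\sqrt\delta+H^2/n\big),\qquad \|\Delta R\|_2^2\le CH^2/n^2.
\]
By (\ref{hell}), $H/n\le\sqrt\delta$, so that $\|\Delta q\|_2^2\le CH\sqrt\delta$. Both estimates in (\ref{sobest}) follow from (\ref{hell}).
\end{proof}

\section{Passage from Radial Functions to Support Functions}

Let $L$, $f$ and $q$ be as in Subsection \ref{ent}. The body $M=b_{n-1}^{-1}IL$ has radial function $q$ and support function $F^\#f$. It is convex by Busemann's theorem. The next lemma uses convexity to compare the two functions.

\begin{lemma}\label{conv}
Let $M\in\K$ have radial function $q$ and support function $h$, and let $w=h-q\ge0$. If $\Delta q\in L^2(\sn)$, then
\begin{align}
\int qw&\le\|q\|_\infty\|\nabla q\|_2,\label{c1}\\
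\int qw&\le\|\nabla q\|_2^2-\int w\,\Delta q.\label{c2}
\end{align}
\end{lemma}

\begin{proof}
The functions $h$ and $1/q$ are the support functions of $M$ and $M^\circ$, so they are Lipschitz. At almost every $\theta\in\sn$, the gradients of their $1$-homogeneous extensions are the points
\[
x=h\,\theta+\nabla h\in M,\qquad y=q^{-1}\theta-q^{-2}\nabla q\in M^\circ.
\]
Multiplying the inequality $x\cdot y\le1$ by $q^2$, we get
\[
qw\le\nabla h\cdot\nabla q.
\]
Since $|\nabla h|\le|x|\le\|q\|_\infty$, integration gives (\ref{c1}). To obtain (\ref{c2}), write $\nabla h=\nabla q+\nabla w$ and integrate the second term by parts.
\end{proof}

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. For $n\ge n_1$, every $K\in\K$ has an invertible linear image $L$ such that $f=\rho_L^{n-1}$ satisfies $\|f\|_1=1$ and
\begin{equation}\label{mainest}
\|F^\#f\|_1\le\|f\|_{n/(n-1)}^{\varepsilon_n},\qquad \varepsilon_n=Cn^{-1/5}.
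\end{equation}
\end{theorem}

\begin{proof}
Take $L$ from Lemma \ref{pos} and apply Lemma \ref{conv} to $M=b_{n-1}^{-1}IL$, so that $w=F^\#f-q$. By (\ref{p2}), there are absolute constants $c_0,C_0$ with $c_0\le q\le C_0$. Hence $0\le w\le C_0$. We claim that
\begin{equation}\label{claim}
\int w\le Cn^{-1/5}\delta.
\end{equation}
The nonconstant harmonics of $q$ have degree at least four, so
\begin{equation}\label{gap}
\|\nabla q\|_2^2\le n^{-1}\|\Delta q\|_2^2.
\end{equation}

Suppose first that $\delta\ge n^{-2/5}$. Then (\ref{c1}), (\ref{gap}) and (\ref{sobest}) give
\[
\int w\le Cn^{-1/2}\delta^{1/4}=Cn^{-1/2}\delta^{-3/4}\,\delta\le Cn^{-1/5}\delta.
\]

Suppose next that $\delta<n^{-2/5}$. Comparing $|\Delta P|$ and $|\Delta R|$ with $c_0/4$ at each point and using $w\le C_0$, we see that
\[
w|\Delta P|\le\frac{c_0}4\,w+C|\Delta P|^6,\qquad w|\Delta R|\le\frac{c_0}4\,w+C|\Delta R|^2.
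\]
Substitution in (\ref{c2}) yields
\[
\frac{c_0}2\int w\le\|\nabla q\|_2^2+C\|\Delta P\|_6^6+C\|\Delta R\|_2^2.
\]
By (e), $\|\Delta P\|_6\le C\|\Delta P\|_2\le C\|\Delta q\|_2$. Hence (\ref{gap}) and (\ref{sobest}) imply
\[
\int w\le C\big(n^{-1/2}\delta+\delta^{3/2}+n^{-1}\delta\big)\le Cn^{-1/5}\delta.
\]
This proves (\ref{claim}).

It follows that $\|F^\#f\|_1=1+\int w\le e^{\varepsilon_n\delta}$. On the other hand, Jensen's inequality gives
\[
\int f^{n/(n-1)}=\int f\,\exp\Big(\frac{\log f}{n-1}\Big)\ge\exp\Big(\frac{n\delta}{n-1}\Big).
\]
Thus $e^\delta\le\|f\|_{n/(n-1)}$, and (\ref{mainest}) follows.
\end{proof}

\section{Polar Intersection Bodies and Areas in Normed Spaces}

We fix $n_0\ge n_1$ so that $\varepsilon_n\le1/2$ for all $n\ge n_0$.

\subsection{Volume Estimates}
For $K\in\K$, define
\[
\Phi(K)=\Big(\frac{b_{n-1}}{b_n}\Big)^nV_n((IK)^\circ)\,V_n(K)^{n-1},\qquad
\alpha(K)=\inf_{\mathcal E}\frac{V_n(K\triangle\mathcal E)}{V_n(K)}.
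\]
The infimum is taken over centered ellipsoids $\mathcal E$ with $V_n(\mathcal E)=V_n(K)$. Both quantities are invariant under invertible linear maps. For $\Phi$, this follows from $I(TK)=|\det T|\,(T^{-1})^TIK$. With $f=\rho_K^{n-1}$, polar coordinates give
\begin{equation}\label{phi}
\Phi(K)=\|f\|_{n/(n-1)}^n\int(F^\#f)^{-n}.
\end{equation}
In particular, $\Phi=1$ on ellipsoids. Inequality (\ref{A}) says that $\Phi(K)\ge1$.

\begin{theorem}\label{polar}
If $n\ge n_0$ and $K\in\K$, then
\[
\Phi(K)\ge1+\tfrac18\,\alpha(K)^2.
\]
In particular, (\ref{A}) holds. Equality in (\ref{A}) occurs if and only if $K$ is an ellipsoid.
\end{theorem}

\begin{proof}
Replace $K$ by the body $L$ from Theorem \ref{main}, and put $N=\|f\|_{n/(n-1)}\ge\|f\|_1=1$. By (\ref{phi}), Jensen's inequality and (\ref{mainest}),
\begin{equation}\label{lower}
\Phi(K)\ge N^n\,\|F^\#f\|_1^{-n}\ge N^{(1-\varepsilon_n)n}\ge N^{n/2}\ge1.
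\end{equation}
If $\Phi(K)=1$, then $N=1$. Hence $f$ is constant and $L$ is a ball.

To get the remainder term, let $p=(f/N)^{n/(n-1)}$, so that $\int p=1$. If $B$ is the centered ball with the same volume as $L$, then
\[
\|p-1\|_1=V_n(L\triangle B)/V_n(L)\ge\alpha(K).
\]
Write $\beta=\int\sqrt p$. The H\"older and Cauchy--Schwarz inequalities give
\begin{gather*}
N^{-1}=\int p^{1-1/n}\le\beta^{2/n},\\
\|p-1\|_1^2\le\|\sqrt p-1\|_2^2\,\|\sqrt p+1\|_2^2=4(1-\beta^2).
\end{gather*}
Therefore $N^{n/2}\ge\beta^{-1}\ge(1-\alpha(K)^2/4)^{-1/2}\ge1+\alpha(K)^2/8$.
\end{proof}

We add two comments on the relation to (\ref{bus}).

\smallskip
{\bf 1.} The Blaschke--Santal\'o inequality gives $V_n(IK)\le b_n^2/V_n((IK)^\circ)$. Thus (\ref{A}) implies (\ref{bus}) for $K\in\K$, in the same way as Petty's conjectured inequality implies his projection inequality.

\smallskip
{\bf 2.} Theorem \ref{main} is stronger still. For $n\ge n_0$, every $K\in\K$ has a linear image $L$ such that the mean width of $IL$ is at most that of $IB$, where $B$ is the centered ball with the volume of $L$.

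\subsection{The Isoperimetric Inequality}

\begin{theorem}\label{isop}
Let $n\ge n_0$ and $K\in\K$.

{\rm(i)} Inequality (\ref{B}) holds for every bounded Lipschitz domain $\Omega$. Equality occurs if and only if $K$ is an ellipsoid and $\overline\Omega$ is homothetic to $K$.

{\rm(ii)} The unit sphere satisfies $\Ha^{n-1}_K(\partial K)\ge nb_n$, with equality if and only if $K$ is an ellipsoid.
\end{theorem}

\begin{proof}
Since $IK$ is convex, the body $W=(IK)^\circ$ has the support function $h_W(u)=1/V_{n-1}(K\cap u^\perp)$. The Wulff inequality \cite[Chapter 20]{Ma} states that
\[
\int_{\partial\Omega}h_W(\nu)\,dS\ge n\,V_n(W)^{1/n}\,V_n(\Omega)^{(n-1)/n},
\]
with equality when $\overline\Omega=W$. By (\ref{haus}), it can be written as
\begin{equation}\label{wulff}
\Ha^{n-1}_K(\partial\Omega)\ge\Phi(K)^{1/n}\;n\,b_n^{1/n}\,\Ha^n_K(\Omega)^{(n-1)/n}.
\end{equation}
Theorem \ref{polar} now gives (\ref{B}). Equality forces $\Phi(K)=1$, so the norm is Euclidean. The rest of (i) is the equality case of the classical isoperimetric inequality. For (ii), take $\Omega$ to be the interior of $K$ and recall that $\Ha^n_K(K)=b_n$.
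\end{proof}

\subsection{Low Dimensions}

\begin{proposition}\label{low}
For $2\le n\le5$, there are smooth bodies in $\K$, arbitrarily close to the Euclidean ball, for which (\ref{A}) fails and (\ref{B}) fails for some $\Omega$. For $n=3$, there are such bodies with $\Ha^2_K(\partial K)<4\pi$.
\end{proposition}

\begin{proof}
Let $Z$ be a real spherical harmonic of even degree $k\ge2$ with $\|Z\|_2=1$, so that $\|\nabla Z\|_2^2=\Lambda_k$. The classical formula for the multipliers of $F$ (see, e.g., \cite{ANRY}) reads
\[
\mu_k:=(n-1)\lambda_k=(-1)^{k/2}\,\frac{(n-1)\cdot1\cdot3\cdots(k-1)}{(n-1)(n+1)\cdots(n+k-3)}.
\]
Define $K_t$ by $\rho^{n-1}=f=1+(n-1)tZ$. For small $|t|$ this is a smooth body in $\K$, and $q=Ff=1+t\mu_kZ$. All expansions below are uniform on $\sn$.

The maximum in (\ref{max}) is attained at $u=\theta+t\mu_k\nabla Z+O(t^2)$. Hence
\[
F^\#f=1+t\mu_kZ+\tfrac12t^2\mu_k^2|\nabla Z|^2+O(t^3).
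\]
Also $\int f^{n/(n-1)}=1+nt^2/2+O(t^3)$. By (\ref{phi}),
\begin{equation}\label{var1}
\Phi(K_t)=1+\frac{nt^2}2\Big[n-1-\mu_k^2(\Lambda_k-n-1)\Big]+O(t^3).
\end{equation}
For $k=4$ we have $\mu_4=3/(n+1)$, and the bracket equals
\[
\frac{(n+4)(n^2-3n-16)}{(n+1)^2}.
\]
This is negative for $2\le n\le5$, so (\ref{A}) fails for small $t\ne0$. Since (\ref{wulff}) is an equality for $\overline\Omega=(IK_t)^\circ$, (\ref{B}) fails as well.

Next, the outer normal of $K_t$ at $\rho(\theta)\theta$ is $\nu=\theta-t\nabla Z+O(t^2)$. Thus
\[
q(\nu)=1+t\mu_kZ-t^2\mu_k|\nabla Z|^2+O(t^3).
\]
Writing (\ref{haus}) in polar coordinates, we obtain
\begin{equation}\label{var2}
\begin{split}
\frac{\Ha^{n-1}_{K_t}(\partial K_t)}{nb_n}&=\int\frac{f\,\sqrt{1+|\nabla\log\rho|^2}}{q(\nu)}\\
&=1+t^2\Big[\frac{\Lambda_k}2+\mu_k(\Lambda_k-n+1)+\mu_k^2\Big]+O(t^3).
\end{split}
\end{equation}
For $n=3$ and $k=6$ we have $\Lambda_6=42$ and $\mu_6=-5/8$. The bracket equals $21-25+25/64<0$.
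\end{proof}

Both brackets vanish for $k=2$, as linear invariance requires. If $n\ge4$ and $k\ge4$, then $\mu_k\ge-3/7$, so the bracket in (\ref{var2}) is positive. The bracket in (\ref{var1}) with $k=4$ is positive for $n\ge6$. These computations suggest the following exact ranges, which our estimates do not reach.

\begin{conjecture}
Inequality (\ref{C}) holds for all $n\ge4$. Inequalities (\ref{A}) and (\ref{B}) hold for all $n\ge6$.
\end{conjecture}

\end{document}
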